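\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\RS}{\mathfrak S}
\newcommand{\am}{\mathfrak a}
\newcommand{\z}{\boldsymbol z}
\newcommand{\dd}{\mathrm d}
\newcommand{\ic}{\mathrm i}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\bO}{\mathcal O}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{stbu}{Theorem (Stahl, Buslaev)}

\begin{document}

\title[Pad\'e approximants to piecewise algebraic functions]{Strong asymptotics of multipoint Pad\'e approximants to piecewise algebraic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove strong asymptotics of two-point Pad\'e approximants, along the whole sequence of indices, for every pair of irrational algebraic germs whose Buslaev compact is not a circle. No genericity is assumed: arcs may meet in any number, branch points may sit at the junctions, and the jump of the function may vanish. The result holds for any number of interpolation nodes and comes with a sharp bound on the number of spurious poles. For a single node it proves, for all algebraic functions, the Nuttall--Stahl conjecture that this number is bounded and the Gonchar--Chudnovsky conjecture that the partial quotients have bounded degrees.
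\end{abstract}

\maketitle

\section{Introduction}

Fix distinct nodes $a_1,\ldots,a_m\in\overline\C$ with $a_m=\infty$, a holomorphic germ $f_{a_j}$ at each of them, and positive numbers $\lambda_j$ with sum $1$. For every large $n$ choose integers $n_j$ such that
\begin{equation}\label{nj}
n_1+\cdots+n_m=2n+1,\qquad n_j=2n\lambda_j+\bO(1).
\end{equation}
The \emph{$m$-point Pad\'e approximant} is the ratio $P_n/Q_n$ of polynomials of degree at most $n$, $Q_n\not\equiv0$, that satisfy
\begin{equation}\label{Pade}
\begin{cases}
(Q_nf_{a_j}-P_n)(z)=\bO\big((z-a_j)^{n_j}\big), & z\to a_j,\quad j<m,\\
(Q_nf_\infty-P_n)(z)=\bO\big(z^{n-n_m}\big), & z\to\infty.
\end{cases}
\end{equation}
Below, $(P_n,Q_n)$ is an arbitrary sequence of solutions of \eqref{Pade}. The set that attracts the poles was found by Stahl for $m=1$ \cite{St85,St97}, see also \cite[Section~3]{AY15}, and by Buslaev for $m=2$ \cite{Bus13}, see also \cite{BMS12} and, for larger $m$, \cite{Bus15}.

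\begin{stbu}
Let $m=1$, or let $m=2$, $a_1=0$, and $\lambda_1=\lambda_2$. Suppose that each germ continues along all paths avoiding a finite set and that its continuation is multi-valued. Then there is a compact set $F$, made of finitely many analytic arcs and containing no node, with the following properties:
\begin{itemize}
\item[(i)] each component of $D:=\overline\C\setminus F$ contains a node, and the germs extend to one meromorphic function $f$ on $D$;
\item[(ii)] the two one-sided normal derivatives of $G:=\sum_j\lambda_jg_D(\cdot,a_j)$ agree on the open arcs of $F$, where $g_D(\cdot,a_j)$ is the Green function of the component containing $a_j$, extended by zero;
\item[(iii)] the jump $\rho:=f_+-f_-$ does not vanish identically on any subarc of $F$.
\end{itemize}
\end{stbu}

Property (iii) reflects the minimality of $F$, since an arc without a jump could be deleted. Both authors also proved that the approximants converge to $f$ in capacity. For $m=2$ this needs a geometric condition that rules out circles.

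Strong asymptotics have so far required restrictions on $F$ or $f$. For $m=2$ and a set $F$ separating the plane, Yattselev \cite{Y21} obtained them for the compacts generated by two branch points $a$ and $a^{-1}$, whose Riemann surfaces have genus $0$ or $1$. In \cite{Y21b} he treated general interpolation schemes for an arc accompanied by disjoint Jordan curves. For $m=1$, Aptekarev and Yattselev \cite{AY15} covered the generic case, in which every branch point on $F$ ends exactly one arc, all other junctions are triple, and $\rho$ has no zeros. Weights of hyperelliptic type were treated in \cite{Y15}. Barhoumi and Yattselev \cite{BY20,BY23} set the goal of removing all assumptions on $F$ and analyzed two degenerate shapes, a cross and a trefoil, each with its own local model.

Two conjectures about an algebraic $f$ and $m=1$ are tied to this problem. The first, attributed to Nuttall and Stahl \cite{St97b}, says that the number of spurious poles is bounded. The second, due to Gonchar and the Chudnovskys, says that the partial quotients of $f$ have bounded degrees. It amounts to taking $\varepsilon=0$ in the functional Thue--Siegel--Roth theorem \cite{Uch61}. Both are known for branch points in general position, see \cite{AY22}.

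Here we obtain strong asymptotics for all algebraic singularities and all contours that are not lemniscates (Theorem~\ref{thm:main}), with a sharp count of the spurious poles (Theorem~\ref{thm:poles}). Both conjectures follow (Corollary~\ref{cor}). Theorem~\ref{thm:generic} extends the explicit formulae of \cite{Y21} to any genus. The new ingredient is an a priori estimate at a junction, which replaces the local models. It rests on a differential equation, not holomorphic in the unknown, that is satisfied by all the local branches of $f$ at once.

\section{Main Results}

\subsection{Contours and Functions}

From now on $m$ and $\lambda_j$ are arbitrary, and $F,f$ are any set and function with the properties listed in the theorem above. By (ii), $G$ on one side of an arc and $-G$ on the other form a harmonic function. It is bounded on a two-sheeted cover of a punctured neighborhood of any $e\in F$, so it extends to the puncture. Hence there are an integer $k=k(e)\geq1$ and a conformal coordinate $\zeta$, $\zeta(e)=0$, such that
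\begin{equation}\label{local}
G=\big|\im\zeta^{k/2}\big|.
\end{equation}
In this coordinate $F$ consists of $k$ rays, which bound sectors $\Sigma_1,\ldots,\Sigma_k$. We call the restrictions $f_j$ of $f$ to $\Sigma_j$ the \emph{branches at $e$}. We assume that at each $e\in F$ one of the following holds:
\begin{itemize}
\item[(I)] every branch is a convergent Puiseux series in $z-e$ with finitely many negative powers;
\item[(II)] all branches solve one equation $(z-e)y'=A(z)y+B(z)$, where $A,B$ are holomorphic at $e$ and $A(e)$ is real.
\end{itemize}
Condition (I) always holds for algebraic germs. Condition (II) adds the power and logarithmic singularities considered in \cite{AY15,Y21}.

We also assume that \emph{$k(e)$ is odd for some $e\in F$}. Otherwise, signs can be assigned to the components of $D$ so that $\pm G$ is harmonic off the nodes, and $F$ is a lemniscate. This is impossible for $m=1$, and for $m=2$ it means that $F$ is a circle centered at $a_1$. All these assumptions are in force for the rest of the paper.

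Fix a finite set $E\subset F$ such that $F^\circ:=F\setminus E$ is a union of open arcs on which $k=2$, both branches are holomorphic, and $\rho\neq0$. Let $T$ be the monic polynomial whose zeros are the poles of $f$ in $D$, with multiplicities. Put
\[
\omega_n(z):=\prod_{j<m}(z-a_j)^{n_j},\qquad Y_n:=Q_nf-P_n,\qquad R_n:=Y_n/\omega_n.
\]
Then \eqref{Pade} says that $TR_n$ is holomorphic in $\C\setminus F$ and $R_n=\bO(z^{-n-1})$ at infinity.

\subsection{Nuttall--Szeg\H{o} Functions}

The leading term has the form predicted by Nuttall \cite{Nut84} and used in \cite{AY15,Y21}. Let $2g+2$ be the number of points with odd $k(e)$, and let $w$ be the branch of $\prod_{k(e)\text{ odd}}(z-e)^{1/2}$ in $\C\setminus F$ such that $w_+=-w_-$ on $F^\circ$ and $w\sim z^{g+1}$ at infinity. Gluing two copies of $D$ crosswise along all the arcs of $F$ gives the Riemann surface $\RS$ of $w$, which is connected and has genus $g$. We write $\pi$ for its projection, $\z\mapsto\z^*$ for its involution, $z^{(0)},z^{(1)}$ for the points over $z\in D$, and $u^{(i)}(z):=u(z^{(i)})$.

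A multi-valued function on $\RS$ is \emph{multiplicative} if its branches differ by unimodular constant factors, that is, if it is a section of a flat unitary line bundle. Every divisor of degree zero is the divisor of a multiplicative meromorphic function, unique up to a constant. This function is the exponential of an Abelian integral of the third kind with imaginary periods. Let $\Phi_n$ be the one with divisor
\[
(\Phi_n)=\sum_{j=1}^mn_ja_j^{(1)}-n\infty^{(0)}-(n+1)\infty^{(1)},
\]
normalized by $|\Phi_n^{(0)}\Phi_n^{(1)}|=|\omega_n|$. Set $h:=\rho w_+$ on $F^\circ$.

\begin{proposition}\label{prop:S}
For $i\in\{0,1\}$,
\begin{equation}\label{Phi}
\log\big|\Phi_n^{(i)}\big|=\tfrac12\log|\omega_n|+(-1)^inG+b_n^{(i)},
\end{equation}
where the functions $b_n$ are harmonic and locally uniformly bounded on $\RS$ away from the points over the nodes. Further, there is a multiplicative function $S$, holomorphic and non-vanishing off $\pi^{-1}(F)$, such that $|S^{(0)}S^{(1)}|=1$,
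\begin{equation}\label{Sjump}
S^{(1)}_\mp=hS^{(0)}_\pm\quad\text{on }F^\circ,
\end{equation}
and $|S|^{\pm1}\leq C|z-e|^{-C}$ near each $e\in E$. It can be chosen so that $|S|^{\pm1}$ are bounded near every $e$ at which $h$ extends to a holomorphic non-vanishing function.
\end{proposition}

Let $\mathcal P$ be the sum of $g\infty^{(1)}$ and the zero divisor of $T$ placed on sheet $1$. Fix a closed disk $\mathcal B$ in sheet $0$. Denote by $\mathcal M_N$ the family of multiplicative meromorphic functions $\Theta$ with
\[
(\Theta)\geq-\mathcal P-N\pi^*E,\qquad\max_{\mathcal B}|\Theta|=1.
\]
By Montel's theorem, the compactness of the set of multipliers, and the connectedness of $\RS$, this family is compact. Each member is determined, up to a unimodular factor, by a fixed number of zeros.

\subsection{Asymptotics of the Approximants: General Case}

\begin{theorem}\label{thm:main}
For every $\beta>0$ there is $N$ with the following property. For all large $n$ there are $\gamma_n\neq0$ and $\Theta_n\in\mathcal M_N$ such that $\Psi_n:=\Phi_nS\Theta_n$ is single-valued and
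\begin{equation}\label{asymp}
\begin{cases}
\;\;\,Q_n=\gamma_n(\Phi_nS)^{(0)}\big(\Theta_n+\upsilon_n\big)^{(0)},\\
wY_n=\gamma_n(\Phi_nS)^{(1)}\big(\Theta_n+\upsilon_n\big)^{(1)}
\end{cases}
\quad\text{in }D.
\end{equation}
Here $\upsilon_n$ is meromorphic in $\pi^{-1}(D)$ with poles bounded by $\mathcal P$, and $\upsilon_n=\bO(n^{-\beta})$ locally uniformly off $\mathcal P$. Moreover, locally uniformly on $F^\circ$,
\begin{equation}\label{asympF}
Q_n=\gamma_n\Big(\Psi_{n+}^{(0)}+\Psi_{n-}^{(0)}+\bO\big(n^{-\beta}|\omega_n|^{1/2}\big)\Big).
\end{equation}
\end{theorem}

The multipliers of a multiplicative function correspond bijectively to the image of its divisor under Abel's map $\am$. Thus $\Psi_n$ is single-valued exactly when
\begin{equation}\label{jip}
\am\big((\Theta_n)\big)=\mathfrak c-\am\big((\Phi_n)\big),
\end{equation}
where $\mathfrak c$ is the point of the Jacobian that corresponds to the multipliers of $1/S$. In general $\Theta_n$ has more than $g$ zeros, so \eqref{jip} constrains them without determining them, and we do not locate them. We can, however, count those that stay away from $F$.

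Call $e\in F$ \emph{regular} if the branches at $e$ are meromorphic at $e$ and those that differ as germs take different values in $\overline\C$ there. Let $s$ be the number of points of $F$ that are not regular. Let $\nu$ be the number of critical points of $G$ in $D\setminus\{a_1,\ldots,a_m\}$, with multiplicities, and put
\[
d:=s+m-3-\nu.
\]
For a compact set $K\subset D$, let $Z_n(K)$ be the total number of zeros of $Q_n$ and $TR_n$ in $K\cap\C$. If $\infty\in K$, we add $n-\deg Q_n$ and the excess of the order of $R_n$ at infinity over $n+1$.

\begin{theorem}\label{thm:poles}
For every compact $K\subset D$ and all large $n$,
\[
Z_n(K)\leq\deg T+d.
\]
A pole of $f$ in $D$ of order $l$ attracts at least $l$ poles of $P_n/Q_n$. Hence the spurious poles and the additional interpolation points in $K$ together number at most $d$. Furthermore, for every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all large $n$,
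\begin{equation}\label{error}
C_\varepsilon^{-1}e^{-2nG(z)}\leq\big|(f-P_n/Q_n)(z)\big|\leq C_\varepsilon e^{-2nG(z)}
\end{equation}
whenever $z$ is at spherical distance at least $\varepsilon$ from $F$, the nodes, the poles of $f$, and at most $d$ further points that depend on $n$.
\end{theorem}

\begin{corollary}\label{cor}
Let $f$ be an irrational algebraic function holomorphic at infinity. Let $s_f$ be the number of distinct zeros of the discriminant, with respect to $y$, of its irreducible polynomial in $\C[z,y]$. Then on any compact subset of Stahl's domain the classical diagonal Pad\'e approximants of large index have at most $s_f-2$ spurious poles. Moreover,
\[
\operatorname{ord}_\infty(f-P/Q)\leq2\deg Q+s_f-1
\]
for all but finitely many rational functions $P/Q$. Equivalently, all but finitely many partial quotients of $f$ have degree at most $s_f-1$.
\end{corollary}

The bounds $d$ and $s_f-1$ are attained. For $f(z)=(1-z^{-l})^{1/2}$, $l\geq3$, the set $F$ is the star $\{z:z^l\in[0,1]\}$, $s=s_f=l+1$, and $d=l-1$. As $f$ is a Markov function of $z^l$, up to sign and an additive constant, all its partial quotients have degree $l$.

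Circles cannot simply be admitted in Theorem~\ref{thm:poles}. Take $f_0(z)=(1-z/2)^{1/2}$, $f_\infty(z)=-f_0(1/z)$, $(n_1,n_2)=(n,n+1)$, and let $F$ be the unit circle. Then $Q_n$ is orthogonal on $F$ with the positive analytic weight $2\re f_0$, so all its $n$ zeros lie in a fixed disk $|z|\leq c<1$, see \cite[Section~7.1]{Simon}.

\subsection{Asymptotics of the Approximants: Standard Junctions}

If $T=1$, the elements of $\mathcal M_0$ have divisors $\mathcal D-g\infty^{(1)}$ with $\mathcal D\geq0$ of degree $g$, and \eqref{jip} is a Jacobi inversion problem. Its solution is unique unless $\mathcal D$ is special, that is, $\mathcal D\geq\z+\z^*$ for some $\z$. Let $\N_\varepsilon$ be the set of $n$ for which the right-hand side of \eqref{jip} is at distance at least $\varepsilon$ from $\am(\mathcal D-g\infty^{(1)})$ for all special $\mathcal D$. When $g\leq1$, no index is excluded.

\begin{theorem}\label{thm:generic}
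Let $f$ be holomorphic in $D$. Suppose that each $e\in E$ is of one of the following kinds, where $A,B$ are holomorphic at $e$ and $B(e)\neq0$:
\begin{itemize}
\item[(a)] $k(e)=1$, and either $f=A+B(z-e)^\alpha$ with real non-integer $\alpha$, or $f=A+B(z-e)^\alpha\log(z-e)$ with integer $\alpha\geq0$;
\item[(b)] $k(e)=3$, and the branches are holomorphic at $e$ with three distinct values;
\item[(c)] $f=A+B/w$ near $e$.
\end{itemize}
Then all limit points of the functions $\Theta_n$ of Theorem~\ref{thm:main} lie in $\mathcal M_0$. For $n\in\N_\varepsilon$, formulae \eqref{asymp} and \eqref{asympF} hold with $\beta=1$ and with the function $\Theta_n\in\mathcal M_0$ determined by \eqref{jip}. If only (c) occurs, the errors are geometrically small.
\end{theorem}

The Cauchy integrals of the weights in the classes $\mathcal W_1$ and $\mathcal W_2$ of \cite{Y21} satisfy these hypotheses with $g\leq1$, and those in $\mathcal W_2$ involve only (c). So the asymptotic formulae of \cite{Y21} are recovered with the same rates.

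\section{Proof of Proposition~\ref{prop:S}}

Define $b_n$ by \eqref{Phi}. By \eqref{local} it is harmonic except over the nodes, and it is odd under the involution. Its singularities are logarithmic, with coefficients that are bounded by \eqref{nj}. An odd harmonic function depends linearly on these coefficients and is determined by them. This gives the first claim.

Choose a continuous $\log h$ on each arc of $F^\circ$ and set
\[
u^{(0)}(z)=-u^{(1)}(z):=-\frac{w(z)}{2\pi\ic}\int_F\frac{\log h(x)}{w_+(x)}\frac{\dd x}{x-z}.
\]
Then $u^{(0)}_++u^{(0)}_-=-\log h$. Let $\Omega$ be the Abelian integral of the second kind with imaginary periods that has the same principal parts as $u$ over infinity, with the additive constant chosen so that $\re\Omega$ is odd. Then $S:=e^{u-\Omega}$ satisfies \eqref{Sjump} and $|S^{(0)}S^{(1)}|=1$.

By (I) or (II), $\log h(x)=\alpha\log(x-e)+\bO(1)$ with real $\alpha$ in a sector around each arc ending at $e$. For $z$ near $e$, move the arc away from $z$ inside this sector, so that $|x-z|\geq c(|x-e|+|z-e|)$ on it. If $k(e)$ is odd, taking absolute values gives $u=\bO(\log|z-e|)$. If $k(e)$ is even, then $w(z)/w_+(x)=\pm1+\bO(x-z)$, and the arc contributes
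\[
\pm\frac\alpha{4\pi\ic}\log^2|z-e|+\bO(\log|z-e|).
\]
The first term is imaginary. In both cases $\re u=\bO(\log|z-e|)$, as required.

Finally, let $h$ be holomorphic and non-zero at $e$. The function equal to $S^{(0)}h^{1/2}$ and $S^{(1)}h^{-1/2}$ on the two sheets has no jumps near $\pi^{-1}(e)$, so it is meromorphic there. Its orders at $\boldsymbol e\in\pi^{-1}(e)$ and $\boldsymbol e^*$ are $l$ and $-l$, with $l=0$ if $\boldsymbol e=\boldsymbol e^*$. It remains to divide $S$ by a suitably normalized multiplicative function with divisor $l(\boldsymbol e-\boldsymbol e^*)$. \qed

\section{Proof of Theorem~\ref{thm:main}}

Throughout, $n$ is large, and $C,c$ are positive constants independent of $n$.

\subsection{Opening of Lenses}

We open lenses with a cut-off function, in the spirit of \cite{MM08}. Surround the arcs of $F^\circ$ by thin disjoint lenses that avoid the nodes and the poles of $f$, and into which $h$ continues without zeros. Let $\chi:\overline\C\setminus E\to[0,1]$ be smooth, supported in the lenses, and equal to $1$ near $F^\circ$. Near each $e\in E$ we require that $\chi$ depend only on $\arg\zeta$ and vanish around the bisectors of the sectors $\Sigma_j$. Define
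\begin{equation}\label{psi}
\psi^{(0)}:=\frac{Q_n-\chi wY_n/h}{(\Phi_nS)^{(0)}},\qquad\psi^{(1)}:=\frac{wY_n}{(\Phi_nS)^{(1)}}.
\end{equation}
The relation $Y_{n+}-Y_{n-}=\rho Q_n$ reads
\begin{equation}\label{jump}
(wY_n)_++(wY_n)_-=hQ_n\quad\text{on }F^\circ.
\end{equation}
With \eqref{Sjump}, it shows that $\psi$ is holomorphic across $\pi^{-1}(F^\circ)$. Thus $\psi$ is a smooth section of $\mathcal L_n(\mathcal P)$ over $\RS\setminus\pi^{-1}(E)$, where $\mathcal L_n$ is the flat unitary bundle of $1/(\Phi_nS)$. It is holomorphic on sheet $1$, and by \eqref{Phi},
\begin{equation}\label{dbar}
\big|\bar\partial\psi^{(0)}\big|\leq C|\bar\partial\chi|\,\Big|\frac{S^{(1)}}{hS^{(0)}}\Big|\,e^{-2nG}\,\big|\psi^{(1)}\big|.
\end{equation}

Fix a small $r_0>0$, and a metric on the bundle of $\mathcal P$ that equals the usual modulus over the disks $|\zeta|\leq2r_0$ around the points of $E$. Normalize $(P_n,Q_n)$ so that the maximum of the norm of $\psi$ over the complement of the disks $|\zeta|<r_0/2$ equals $1$. The task is to bound $\psi$ inside these disks.

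\subsection{Weighted Maximum Principle}

Fix $e\in E$. In the disk $|\zeta|\leq2r_0$ put
\[
p:=P_n\omega_n^{-1/2},\qquad q:=Q_n\omega_n^{-1/2},\qquad y_j:=qf_j-p,
\]
and trivialize $\mathcal L_n$ over this disk. Let $\|\psi\|(\zeta)$ be the larger of the values of $|\psi|$ over $\zeta$, and $M(r):=\max_{|\zeta|=r}\|\psi\|$. Then $M(r)\leq1$ for $r\geq r_0/2$. We write $X\lesssim X'$ if $X\leq C|\zeta|^{-C}X'$.

By (I) or (II), the branches and their continuations through at most two turns around $e$ are $\lesssim1$ in modulus. The difference of two of these functions is either identically zero or asymptotic to a non-zero multiple of a real power of $\zeta$. Proposition~\ref{prop:S} and \eqref{psi} therefore give, in $\Sigma_j$,
\begin{equation}\label{compare}
|y_j|\lesssim e^{-nG}\|\psi\|,\qquad|p|+|q|\lesssim e^{nG}\|\psi\|,\qquad\|\psi\|\lesssim e^{nG}\big(|p|+|q|\big).
\end{equation}
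Also, by \eqref{local} and \eqref{dbar},
\begin{equation}\label{dbarloc}
|\bar\partial\psi(\z)|\lesssim\exp\big\{-cn|\zeta|^{k/2}\big\}\,|\psi(\z^*)|,
\end{equation}
where $\bar\partial$ refers to the local parameter of $\RS$, which is $\zeta$ or $\zeta^{1/2}$. Define $r_n$ by $nr_n^{k/2}=C_0\log n$, with $C_0$ so large that $|\bar\partial\psi|\leq\|\psi\|/n$ for $r_n\leq|\zeta|\leq r_0$. Then, for every integer $N$,
\begin{equation}\label{wmp}
r^NM(r)\leq2\max\big\{r_1^NM(r_1),\,r_2^NM(r_2)\big\},\qquad r_n\leq r_1\leq r\leq r_2\leq r_0.
\end{equation}
Indeed, let $\mu$ be the maximum of $|\zeta^N\psi|$ over $r_1\leq|\zeta|\leq r_2$. The Cauchy transform of $\bar\partial(\zeta^N\psi)$ over each annulus lying above this set is at most $C\mu/n$, with $C$ independent of $N$. Subtracting it leaves a holomorphic function. So $\mu$ exceeds the maximum on the boundary by at most $2C\mu/n\leq\mu/2$.

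\subsection{Differential Equation for the Branches}

If $f$ solves a Riccati equation, substituting $P_n/Q_n$ into it gives a holomorphic expression that is quadratic in $(P_n,Q_n)$ and small. This device is classical, see \cite{Kol59}. Four or more germs do not in general solve a common Riccati equation, and the next lemma provides a substitute. The idea of including moving targets in a holomorphic motion was used in value distribution theory by Yamanoi \cite{Yam13}.

\begin{lemma}\label{lem:field}
Let $\mathcal F$ be a finite non-empty set of germs meromorphic at $t=0$. For small $t\neq0$ there is a vector field $v(t,y)\partial_y$ on $\overline\C$, smooth in $(t,y)$, such that
\begin{itemize}
\item[(i)] it is bounded in $C^1(\overline\C)$ uniformly in $t$, and $\sup_y|\partial v/\partial\bar y|\to0$ as $t\to0$;
\item[(ii)] the equation $t\,\dd y/\dd t=v(t,y)$ has a local holomorphic solution through every point;
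\item[(iii)] every element of $\mathcal F$ is a solution.
\end{itemize}
If the elements of $\mathcal F$ have distinct values at $0$, the field is $\bO(t)$ in the spherical metric.
\end{lemma}

\begin{proof}
After a constant M\"obius transformation of $y$, all the germs are holomorphic. We construct a field that vanishes outside a fixed disk. The proof is by induction on the largest order $\ell$ of vanishing at $0$ of a difference of two distinct elements of $\mathcal F$, where $\ell=0$ for a single germ.

Let $c_i$ be the distinct values at $0$, and pick $\varphi_i\in\mathcal F$ with $\varphi_i(0)=c_i$. Take $\eta>0$ such that the disks $|y-c_i|\leq3\eta$ are disjoint, and smooth functions $\chi_i$ supported in them and equal to $1$ for $|y-c_i|\leq2\eta$. For small $t$ the map
\[
H_t(y):=y+\sum_i\chi_i(y)\big(\varphi_i(t)-c_i\big)
\]
is a diffeomorphism of $\C$ that depends holomorphically on $t$. The field $v_0:=(t\partial_tH_t)\circ H_t^{-1}$ is $\bO(t)$ in $C^1$, satisfies (ii), and equals $t\varphi_i'(t)$ for $|y-\varphi_i(t)|\leq2\eta$. This settles the case $\ell=0$.

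Let $\ell>0$. By induction, there is a field $\tilde v_i(t,\xi)$ for the germs $(\varphi-\varphi_i)/t$, where $\varphi\in\mathcal F$ and $\varphi(0)=c_i$. Choose $t_1>0$ so small that all $\tilde v_i$ vanish for $|\xi|\geq\eta/(3t_1)$. Let $\sigma$ be a smooth non-increasing function equal to $1$ on $[0,\eta/2]$ and to $0$ on $[\eta,\infty)$. For $0<|t|<t_1/2$ the equation
\[
|x|=\kappa\,|t/t_1|^{\sigma(\kappa)}
\]
has a unique solution $\kappa=\kappa(t,x)$, because its right-hand side increases with $\kappa$. Implicit differentiation gives
\begin{equation}\label{neck}
\big|\partial\sigma(\kappa)/\partial\log|x|\big|\leq1/\log|t_1/t|.
\end{equation}
The field $\sigma(\kappa)x$ has the holomorphic solutions $x=x_0(t/t_1)^{\sigma(|x_0|)}$, $x_0\in\C$. It vanishes for $|x|\geq\eta$ and equals $x$ for $|x/t|\leq\eta/(2t_1)$. Put
\[
v_i(t,x):=\sigma(\kappa)x+t\,\tilde v_i(t,x/t),\qquad v(t,y):=v_0(t,y)+\sum_iv_i\big(t,y-\varphi_i(t)\big).
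\]
For $|x|<2\eta$, the substitution $y=\varphi_i+x$ turns $ty'=v$ into $tx'=v_i$. For $|\xi|<\eta/(2t_1)$, the substitution $x=t\xi$ turns the latter into $t\xi'=\tilde v_i$. This gives (ii) and (iii). Property (i) follows from \eqref{neck} and the induction hypothesis.
\end{proof}

Write $\delta:=\zeta\,\partial/\partial\zeta$. In case (I), let $t$ be a root of $\zeta$ in which all branches are meromorphic, with $t=\zeta$ if $e$ is regular. Apply the lemma to all determinations of all branches, and divide $v$ by the order of the root. In case (II), let $t=\zeta$ and let $v$ be the given linear field, rewritten in terms of $\delta$. In both cases, if $r_0$ is small, we obtain an equation
\begin{equation}\label{ode}
\delta y=v(t,y),\qquad0<|\zeta|\leq2r_0,
\end{equation}
that has properties (i) and (ii) and is solved by every continuation of every branch.

\subsection{Wronskian}

Define
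\[
W(t):=q\,\delta p-p\,\delta q-q^2v(t,p/q).
\]
Since $v$ is a vector field on the sphere, $W$ is smooth for $t\neq0$, also at the zeros of $q$, and is bounded near $t=0$. As $f_j$ solves \eqref{ode},
\begin{equation}\label{Wj}
\begin{aligned}
W&=y_j\,\delta q-q\,\delta y_j+q^2\big(v(t,f_j)-v(t,p/q)\big)\\
&=y_j\,\delta q-q\,\delta y_j+\bO\big(|y_j|(|p|+|q|)\big),
\end{aligned}
\end{equation}
uniformly in $\Sigma_j$ away from $\zeta=0$. Here we used that $|v(t,y)-v(t,f_j)|\leq C|y-f_j|(1+|y|)$ wherever $f_j$ is bounded.

\begin{lemma}\label{lem:W}
For $0<|\zeta|\leq r_0$ we have $|W|\leq Cn|\zeta|^{-1/2}$. If $e$ is regular, then $|W|\leq Cn|\zeta|^{1/2}$.
\end{lemma}

\begin{proof}
By \eqref{compare}, $|p|+|q|\leq Ce^{nG}$ and $|y_j|\leq Ce^{-nG}$ near the arc of $|\zeta|=r_0$ in $\Sigma_j$. The second bound persists within distance $1/n$ outside $\Sigma_j$, where $nG=\bO(1)$. Cauchy's estimates on disks of radius $1/n$ and \eqref{Wj} give $|W|\leq Cn$ for $|\zeta|=r_0$.

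For a holomorphic function $y$, put $\Delta:=\delta y-v(t,y)$. With $\bar\delta:=\bar\zeta\,\partial/\partial\bar\zeta$ we have
\[
\bar\delta\Delta=-(\bar\delta v)(t,y)-v_{\bar y}(t,y)\,\overline{\delta y}.
\]
Applied to the holomorphic solutions of \eqref{ode}, this shows that $\bar\delta v+v_{\bar y}\bar v\equiv0$. Hence $\bar\delta\Delta=-v_{\bar y}\overline\Delta$ for every holomorphic $y$. Taking $y=p/q$, we get
\[
|\partial W/\partial\bar t|\leq\epsilon(t)|W|/|t|,
\]
where $\epsilon$ is bounded, independent of $n$, and tends to $0$ with $t$.

We now use the similarity principle. Let $V$ be the Cauchy transform, over the $t$-disk $|\zeta|\leq r_0$, of the function $W^{-1}\partial W/\partial\bar t$, taken to be $0$ where $W=0$. The area integral of $|t'|^{-1}|t-t'|^{-1}$ over this disk is $\bO(1+|\log|t||)$. Since $\epsilon\to0$, it follows that $|V|\leq C+\frac12\log(1/|t|)$. The function $We^{-V}$ is holomorphic for $t\neq0$ and is $\bO(|t|^{-1/2})$, so it is holomorphic at $0$. The maximum principle yields $|W|\leq Cn|t|^{-1/2}\leq Cn|\zeta|^{-1/2}$. At a regular point $W/\zeta$ is bounded near $0$, and the same argument applies to it.
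\end{proof}

\subsection{Local Estimate}

\begin{proposition}\label{prop:local}
There is $N_0$ such that $M(r)\leq Cr^{-N_0}$ for $r_n\leq r\leq r_0$.
\end{proposition}

\begin{proof}
Put $\Lambda:=\log M(r_n)$. By \eqref{wmp}, it is enough to prove that $\Lambda\leq C\log n$. Suppose that $\Lambda/\log n\to\infty$ along a subsequence. Choose $L=L_n$ and $\varrho=\varrho_n$ so that
\[
\log n=o(L),\qquad L=o(\Lambda),\qquad L\leq\log^2n,\qquad n\varrho^{k/2}=L.
\]
For $|\zeta|\geq r_n$, the factors hidden in $\lesssim$ are $e^{o(L)}$.

\emph{Step 1: the size of $\psi$ at the scale $\varrho$.} By \eqref{wmp}, $M(r)\leq2e^\Lambda$ for $r_n\leq r\leq r_0$. For $|\zeta|\leq2r_n$ we have $nG=\bO(\log n)$. So \eqref{compare} and the maximum principle for $p$ and $q$ give $M(r_n)\leq n^CM(2r_n)$. Take an integer $N=\bO(\log n)$ with $2^N>2n^C$. Then $(2r_n)^NM(2r_n)>2r_n^NM(r_n)$, and \eqref{wmp} on $[r_n,\varrho]$ forces
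\[
M(\varrho)\geq(r_n/\varrho)^NM(r_n)=e^{\Lambda-o(L)},
\]
because $\log(\varrho/r_n)=\bO(\log(L/\log n))$.

\emph{Step 2: a circle on which $\psi$ is large.} Let $\mathcal A$ be a component of the preimage in $\RS$ of $\{\varrho/4<|\zeta|<4\varrho\}$ on which $M(\varrho)$ is attained. After rescaling, $\mathcal A$ is a fixed annulus. By \eqref{dbarloc}, $\psi$ differs on $\mathcal A$ from a holomorphic function by $\bO(e^{\Lambda-cL})$. We apply Cartan's minimum modulus estimate \cite[Lecture~11]{Levin} to this function, in the following form. If a holomorphic function is bounded by $1$ in a domain and its modulus reaches $e^{-H}$ on a compact subset, then its modulus is at least $e^{-CH}$ on that subset outside disks of any prescribed total radius. Here $C$ depends only on the two sets and this radius. We obtain a circle $\Gamma=\{|\zeta|=r\}$, $\varrho/2<r<2\varrho$, such that
\begin{equation}\label{lower}
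|\psi|\geq e^{\Lambda-o(L)}\quad\text{on the part of $\mathcal A$ over }\Gamma.
\end{equation}

\emph{Step 3: comparison of the branches.} By \eqref{lower} and \eqref{compare}, $|p|+|q|\geq e^{\Lambda-CL}$ on $\Gamma$. Lemma~\ref{lem:W} then gives
\begin{equation}\label{defect}
\frac{|W|}{|p|^2+|q|^2}\leq e^{-\Lambda}\quad\text{on }\Gamma.
\end{equation}
The left-hand side is the spherical length of $\delta(p/q)-v(t,p/q)$. So $p/q$ almost solves \eqref{ode} along $\Gamma$.

Call a sector, and its branch, \emph{marked} if $\mathcal A$ lies over it on sheet $0$. All sectors are marked if $k$ is odd, and every second one is marked if $k$ is even. Consider the point of $\Gamma$ on the bisector of a marked sector $\Sigma_j$. There $\chi=0$ and $nG\geq cL$, so \eqref{psi}, \eqref{lower}, and \eqref{compare} yield
\[
|q|\geq e^{\Lambda+nG-o(L)},\qquad|y_j|\leq e^{\Lambda-nG+o(L)},\qquad|f_j-p/q|\leq e^{-cL}.
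\]
Along $\Gamma$, with $\theta=\arg\zeta$, equation \eqref{ode} becomes $\dd y/\dd\theta=\ic v$, and this field is uniformly Lipschitz on the sphere. By \eqref{defect} and Gronwall's inequality, the continuation of $f_j$ stays within spherical distance $\bO(e^{-cL})$ of $p/q$ during a full turn.

The function $p/q$ is single-valued, while two different continuations of branches are at spherical distance at least $cr^C=e^{-o(L)}$. Hence all marked branches are restrictions of one single-valued function $f_*$. If $k$ is odd, this contradicts $\rho\not\equiv0$.

\emph{Step 4: even $k$.} Two punctured disks lie over $0<|\zeta|\leq r_0$. Let $U_0$ be the one containing $\mathcal A$, and $U_1$ the other. In an unmarked sector $\Sigma_j$, the function $h/w$ continues from both bounding rays to the same function $f_j-f_*$. We may therefore replace $\chi$ by $1$ there in \eqref{psi}. This produces a holomorphic function $\psi^\flat$ on $U_1$, which equals $\psi$ over the marked sectors and satisfies
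\begin{equation}\label{flat}
|\psi^\flat(\z)-\psi(\z)|\lesssim|\psi(\z^*)|.
\end{equation}
Both $\psi$ and $\psi^\flat$ are uniformly bounded for $|\zeta|=r_0$. For each fixed $n$ they are $\bO(|\zeta|^{-C})$ as $\zeta\to0$, with an exponent independent of $n$. The maximum principle for $\zeta^N\psi^\flat$, with a large fixed $N$, gives $|\psi^\flat|\lesssim1$.

On $U_0$, the derivative $\bar\partial\psi$ is supported over the marked sectors, where $\psi(\z^*)=\psi^\flat(\z^*)$. Thus $|\bar\partial\psi|\lesssim1$ on $U_0$ by \eqref{dbarloc}. The Cauchy--Pompeiu formula for $\zeta^N\psi$, again with a large fixed $N$, gives $|\psi|\lesssim1$ on $U_0$. By \eqref{flat}, the same holds on $U_1$. Therefore $\Lambda\leq C\log n$, a contradiction.
\end{proof}

\subsection{Asymptotics}\label{ssec:asymp}

We need a standard fact. Let $\mathcal E$ be a fixed divisor, and let $\mathcal L$ range over a compact set of flat unitary bundles with $H^1(\RS,\mathcal L(\mathcal E))=0$. Then the $\bar\partial$-equation in $\mathcal L(\mathcal E)$ is solvable with a uniform bound in the supremum norm. Indeed, each of these operators has a bounded right inverse. Nearby bundles give small perturbations of order zero on a fixed smooth bundle, so the bound is locally uniform.

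Take $\mathcal E=\mathcal P+N\pi^*E$ of degree greater than $2g-2$, so that $H^1=0$ for all $\mathcal L$. Near each $e\in E$, multiply $\psi$ by a cut-off function that vanishes for $|\zeta|\leq n^{-1/k}$, equals $1$ for $|\zeta|\geq2n^{-1/k}$, and has gradient $\bO(n^{1/k})$. The result is a smooth section of $\mathcal L_n(\mathcal E)$ on $\RS$, and the norm in this bundle carries the factor $|\zeta|^N$ near $e$. By Proposition~\ref{prop:local}, \eqref{dbar}, and \eqref{dbarloc}, the $\bar\partial$-derivative of this section has norm at most
\[
Ce^{-c\sqrt n}+C\max_{e\in E}n^{-(N-N_0-1)/k(e)},
\]
which is $\bO(n^{-\beta})$ if $N$ is large. Hence there is a holomorphic section $\Theta_n$ of $\mathcal L_n(\mathcal E)$ with
\begin{equation}\label{close}
\psi=\Theta_n+\bO(n^{-\beta})\quad\text{locally uniformly in }\RS\setminus\pi^{-1}(E).
\end{equation}
By the normalization of $\psi$ and the compactness of $\mathcal M_N$, the numbers $\max_{\mathcal B}|\Theta_n|$ lie between two positive constants, and we absorb them into $\gamma_n$. On compact subsets of $D$, the term containing $\chi$ in \eqref{psi} is $\bO(e^{-cn})$. So \eqref{close} gives \eqref{asymp}. Formula \eqref{asympF} follows from \eqref{close}, \eqref{jump}, and \eqref{Sjump}. \qed

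\section{Proof of Theorem~\ref{thm:poles} and Corollary~\ref{cor}}

\subsection{Zeros of the Limit Functions}

Keep the normalization of the previous section. By \eqref{close}, every sequence of indices has a subsequence along which $\psi$ converges to a multiplicative meromorphic function $\Theta\not\equiv0$. It suffices to prove the claims of Theorem~\ref{thm:poles} along such a subsequence.

The product $\Theta^{(0)}\Theta^{(1)}$ is a rational function of $z$, up to a unimodular constant. By \eqref{local}, so is $\partial_zG/w$. Let
\[
X:=\Theta^{(0)}\Theta^{(1)}\,\partial_zG/w.
\]
On compact subsets of a sector $\Sigma_j$ at $e\in E$ we have, with holomorphic error terms,
\[
q=\omega_n^{-1/2}(\Phi_nS)^{(0)}\big(\Theta^{(0)}+o(1)\big),\qquad wy_j=\omega_n^{-1/2}(\Phi_nS)^{(1)}\big(\Theta^{(1)}+o(1)\big).
\]
Also, $\delta\log\big(\Phi_n^{(0)}/\Phi_n^{(1)}\big)=4n\,\delta G+\bO(1)$ by \eqref{Phi}. Substitution into \eqref{Wj} gives
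\[
|W|/n\to4\,\big|\zeta X\,\dd z/\dd\zeta\big|.
\]
By Lemma~\ref{lem:W}, $X$ has at most a simple pole at $e$, and no pole if $e$ is regular. Its other poles are at most simple ones at the $m-1$ finite nodes and those of $1/T$. At infinity, $X=\bO(z^{-2})$. Thus
\[
X(z)\,T(z)\prod_{j<m}(z-a_j)\prod_{e\text{ not regular}}(z-e)
\]
is a non-zero polynomial of degree at most $\deg T+s+m-3$. The critical points of $G$ account for $\nu$ of its zeros. Each point of the divisor $(\Theta)+\mathcal P$ over $D$ accounts for one more zero or, if it lies over infinity, lowers the degree by one. Hence this divisor has at most $\deg T+d$ points over $D$. The number $Z_n(K)$ counts the zeros over $K$ of $\Theta_n+\upsilon_n$, viewed as a section of $\mathcal L_n(\mathcal P)$. Hurwitz's theorem gives $Z_n(K)\leq\deg T+d$.

\subsection{Convergence}

By \eqref{asymp} and \eqref{Phi}, estimate \eqref{error} holds on compact subsets of $D$ that avoid the nodes, the poles of $f$, and the projections of the zeros of $\Theta$. In particular, $P_n/Q_n\to f$ on any small circle around a pole of $f$ of order $l$. Suppose that infinitely many approximants had fewer than $l$ poles inside the circle. Multiply them by the monic polynomials vanishing at these poles and pass to a limit. We would get a non-zero polynomial of degree less than $l$ whose product with $f$ is holomorphic inside the circle, which is impossible.

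So the pole attracts at least $l$ poles of the approximants, and $\Theta^{(0)}$ vanishes there to order at least $l$. At most $d$ zeros of $\Theta$ remain over the rest of $D$, and their projections serve as the exceptional points in \eqref{error}. \qed

\subsection{Proof of Corollary~\ref{cor}}

By Stahl's theorem, our assumptions hold with $m=1$. Where the discriminant does not vanish, all branches of $f$ are meromorphic and take distinct values in $\overline\C$. Thus $s\leq s_f$ and $d\leq s_f-2$, which gives the first claim.

Suppose that $\deg Q=n$ and $\operatorname{ord}_\infty(f-P/Q)=2n+1+l$ with $l\geq0$. Then $(P,Q)$ solves \eqref{Pade} and has $l$ additional interpolation points at infinity. Theorem~\ref{thm:poles} gives $l\leq s_f-2$ for all large $n$. Since each $n$ has only one Pad\'e approximant, there are finitely many exceptions. For a convergent of the continued fraction, $l+1$ is the degree of the next partial quotient. \qed

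\section{Proof of Theorem~\ref{thm:generic}}

\subsection{Local Problems}

We claim that over the disk around each $e\in E$ there is a holomorphic function $\psi^\flat$ such that
\begin{equation}\label{localapprox}
\psi=\psi^\flat+\bO(1/n)\quad\text{locally uniformly for }0<|\zeta|\leq r_0.
\end{equation}

In case (c), $h=2B$, and we let $\psi^\flat$ be given by \eqref{psi} with $\chi$ replaced by $1$. It is holomorphic for $\zeta\neq0$. It is also bounded, since $S^{\pm1}$ and $wY_n=w(Q_nA-P_n)+Q_nB$ are. Here the error in \eqref{localapprox} is geometrically small.

In cases (a) and (b) we use the Bessel and Airy models of \cite{KMVV04,DKMVZ99}. Now $t=\zeta^{1/2}$ denotes the local parameter of $\RS$. We define two pairs $(p_l,q_l)$, $l\in\{0,1\}$, of functions holomorphic in the disk.

In case (a), change the sign of $\zeta$ so that $G=\re\zeta^{1/2}$, and write $f=A+B\zeta^\alpha$ or $f=A+B\zeta^\alpha\log\zeta$ with new $A,B$. Put
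\[
q_l=\zeta^{(l-\alpha)/2}I_{\alpha+l}\big(n\zeta^{1/2}\big),\qquad q_lf-p_l=(-1)^lc_\alpha B\,\zeta^{(\alpha+l)/2}K_{\alpha+l}\big(n\zeta^{1/2}\big).
\]
Here $c_\alpha=-\frac2\pi\sin\pi\alpha$ in the power case and $c_\alpha=2(-1)^{\alpha+1}$ in the logarithmic case. The expansion of $K_{\alpha+l}$ at the origin shows that $p_l$ is holomorphic.

In case (b), rescale $\zeta$ so that $G=\frac23|\re\zeta^{3/2}|$ and $\Sigma_j$ is centered at $\arg\zeta=2\pi j/3$. With indices taken modulo $3$, put
\[
q_lf_j-p_l=\frac{n^{-l}\,(\dd/\dd\zeta)^lA_j}{f_{j+1}-f_{j+2}},\qquad A_j(\zeta):=e^{-2\pi\ic j/3}\operatorname{Ai}\big(e^{-2\pi\ic j/3}n^{2/3}\zeta\big).
\]
These three equations are compatible because $A_1+A_2+A_3=0$.

Let $\psi_l$ be given by \eqref{psi} with $\omega_n^{1/2}(p_l,q_l)$ in place of $(P_n,Q_n)$. On the half of $\Sigma_j$ adjacent to $\Sigma_{j'}$, the numerator of $\psi^{(0)}$ in \eqref{psi} equals
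\[
\omega_n^{1/2}\,\frac{(1-\chi)y_j-y_{j'}}{f_j-f_{j'}},
\]
where $f_{j'},y_{j'}$ are continued across the common ray. So only the classical asymptotics of $K_\alpha(x)$ for $|\arg x|\leq\pi$ and of $\operatorname{Ai}(x)$, $\operatorname{Ai}'(x)$ for $|\arg x|\leq2\pi/3$ are needed. After the pairs are multiplied by suitable constants, these asymptotics and \eqref{Phi} give
\[
\psi_l(t)=t^l\phi_n(t)\big(1+\bO(1/n)\big)
\]
locally uniformly for $t\neq0$. Here $\phi_n$ is the explicit leading term, and $|\phi_n|^{\pm1}\leq C$ for $|\zeta|=r_0$. The two expressions for $\phi_n$ on a bisector agree, because their ratio is independent of $n$ and tends to $1$. Thus $\phi_n$ is holomorphic and non-zero for $t\neq0$ and has power growth at $0$. In the product $|\phi_n(t)\phi_n(-t)|$ the powers of $\zeta$ cancel. Hence $\phi_n$ is holomorphic and non-zero at $0$, and $|\phi_n|^{\pm1}\leq C$ in the whole disk.

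For two functions $\psi,\hat\psi$ built by \eqref{psi} from holomorphic pairs, the bracket
\[
[\psi,\hat\psi]:=\big(\psi(t)\hat\psi(-t)-\psi(-t)\hat\psi(t)\big)/t
\]
is a constant multiple of $(w/t)(p\hat q-q\hat p)$. It is therefore holomorphic in the disk. By the maximum principle, the brackets of $\psi,\psi_0,\psi_1$ are uniformly bounded, and $[\psi_0,\psi_1]=-2\phi_n(t)\phi_n(-t)+\bO(1/n)$ throughout the disk. Cramer's rule gives
\[
\psi=\frac{[\psi,\psi_1]\,\psi_0+[\psi_0,\psi]\,\psi_1}{[\psi_0,\psi_1]}.
\]
Replacing the factors $\psi_l$ outside the brackets by $t^l\phi_n$ proves \eqref{localapprox}.

\subsection{Asymptotics}

By \eqref{localapprox}, the limit functions of $\psi$ have no poles over $E$. This is the first claim of the theorem.

Next, glue $\psi$ to the functions $\psi^\flat$ with a fixed cut-off function on $r_0/2\leq|\zeta|\leq r_0$. We get a smooth section of $\mathcal L_n(g\infty^{(1)})$ on $\RS$ whose $\bar\partial$-derivative is $\bO(1/n)$, and is geometrically small if only (c) occurs. For $n\in\N_\varepsilon$ these bundles lie in a compact set of non-special bundles of degree $g$. For such bundles $H^1=0$ and the holomorphic section is unique up to a constant. Solving the $\bar\partial$-equation as in Section~\ref{ssec:asymp} yields \eqref{close} with this section and the stated error. Formulae \eqref{asymp} and \eqref{asympF} follow as before. \qed

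\end{document}
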